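\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[top=2cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Uniform fluid limit for zero-range processes]{Uniform fluid limit and supercritical hydrodynamics\\ for the condensing zero-range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
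We determine the jump rates $g$ for which the zero-range process follows its fluid trajectory uniformly in the graph, in the transition rates and in the initial configuration. This happens if and only if $g$ is bounded away from zero and infinity and converges to one in uniform Ces\`aro mean. The fluid limit of Armend\'ariz, Beltr\'an, Cuesta and Jara, proved for a fixed graph and $1\le g(n)\to1$, thus extends to every sequence of graphs on which the density diverges, with exponentially small error probability. We also treat bounded densities and diffusive times. When $g(n)\to1$, we prove the hydrodynamic limit of the symmetric nearest-neighbour process on the torus for all bounded initial profiles, including those that exceed the critical density.
\end{abstract}

\maketitle

\section{Introduction}

In the zero-range process \cite{Spitzer}, particles move on a graph, and a site that holds $n$ of them releases one at a rate proportional to $g(n)$. Suppose that $g$ decreases slowly to a positive constant, as in the family $g(n)=1+b/n$, $b>2$, of \cite{Evans}. Then the invariant product measures only reach a finite critical density, and in equilibrium the excess mass gathers on one site \cite{GSS,AL}.

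On a fixed graph with $N\to\infty$ particles, the dynamics has been described on three time scales. On the slowest one the condensate performs a Markov chain \cite{BL,Seo}. At times of order $N^2$ the sizes of the clusters evolve as a diffusion that loses dimensions until one cluster is left \cite{BJL,BCL}. Times of order $N$ were studied by Armend\'ariz, Beltr\'an, Cuesta and Jara \cite[Theorem 2.9]{ABCJ}. Assuming that $g(n)\to1$ and $g(n)\ge1$, they prove that the occupation numbers, divided by $N$, converge to an explicit piecewise linear path. They also point out that their coupling can be adapted so as to remove the assumption $g\ge 1$. For constant rates the process is a closed Jackson network, and the limit is due to Chen and Mandelbaum \cite{CM}. Clarke, Pang and Wu \cite{CPW} recently obtained a fluid limit, with a rate, for open Jackson networks of growing size. They require constant service rates and dense routing matrices that converge to a kernel.

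Our first result, Theorem \ref{main}, shows that the fluid approximation holds uniformly over all graphs, all transition rates of bounded total intensity per site, and all initial configurations. It gives a necessary and sufficient condition on $g$ for this to be true. The condition requires neither $g\ge1$ nor the convergence of $g$. In particular the fluid limit holds on arbitrary growing graphs, reversible or not, as soon as the number of particles per site diverges, however slowly.

At bounded density the fluid limit fails, and the natural question is that of the hydrodynamic limit. For condensing rates, Stamatakis \cite{Sta} proved it for smooth, strictly subcritical profiles. For general profiles, Loulakis and Stamatakis \cite{LS} derived an equation for generalized Young measures. They obtained a closed equation for the density only conditionally on a two-blocks estimate, and describe the unconditional statement as an open problem; see also the introduction of \cite{ABCJ}. Our second result, Theorem \ref{hydro}, proves this limit for the symmetric nearest-neighbour process in every dimension, whenever $g(n)\to1$. It also covers diverging densities, where the limit is the continuum version of the fluid equation.

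Both limits rest on entropy production, in the spirit of \cite{GPV}, and no coupling is used. The main difficulty for the fluid limit is that a site with few particles may emit at a rate larger than one. The entropy inequality shows that this has no macroscopic effect, although the process is far from equilibrium. For the hydrodynamic limit we use the $H^{-1}$ method, which goes back to Chang and Yau \cite{CY}; see \cite[Chapter 5]{KL} and \cite{GQ,Jara} for its use with zero-range processes. The additional observation is that the condensed mass enters the $H^{-1}$ estimate with a favourable sign, so that it need not be controlled. The $\ell^1$ and $H^{-1}$ contraction arguments for the limit equations are classical; see \cite{Brezis} for the latter.

Our results have two limitations. The condition on $g$ is proved to be necessary for the uniform statement, and we do not characterize the rates for which the non-uniform statement of \cite{ABCJ} holds. The hydrodynamic limit is not proved for asymmetric walks.

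In \S~\ref{setup} we define the model and state the results. The fluid equation is studied in \S~\ref{charac}, and the entropy estimates are proved in \S~\ref{entropy}. We derive the fluid limit in \S~\ref{fluid} and prove that our condition is necessary in \S~\ref{necessity}. Finally, \S~\ref{hydrosec} contains the proof of the hydrodynamic limit.

\section{Setup and results}\label{setup}

\subsection{The zero-range process}

Let $\N_0=\{0,1,\dots\}$ and $\R_+=[0,\infty)$. We write $\|\cdot\|$ for the $\ell^1$ norm of a vector indexed by a finite set. Fix $g:\N_0\to\R_+$ with $g(0)=0$ and $g(n)>0$ for $n\ge1$.

A \emph{network} is a finite set $V$, $|V|\ge2$, together with irreducible transition rates $r(i,j)\ge0$, $r(i,i)=0$. It is \emph{normalized} if
\[
\sum_{j\in V}\big[r(i,j)+r(j,i)\big]\le1\qquad\text{for all }i\in V .
\]
Every network becomes normalized after a linear change of time. We impose no bound on the degrees and no lower bound on the non-zero rates. Let $e_i$ be the indicator of $i\in V$. The zero-range process $(\eta_s)_{s\ge0}$ on $\N_0^V$ has generator
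\[
\mathcal Lf(\eta)=\sum_{i,j\in V}g(\eta(i))\,r(i,j)\,\big[f(\eta-e_i+e_j)-f(\eta)\big].
\]
We denote by $\P_\eta$ and $\E_\eta$ its law and expectation when it starts from $\eta$, and by $(\mathcal F_s)$ its filtration. Our condition on the rates is
\begin{equation}\label{G}\tag{G}
0<\inf_{n\ge1}g(n)\le\sup_{n\ge1}g(n)<\infty,\qquad
\beta(k):=\sup_{m\ge0}\frac1k\sum_{n=m}^{m+k-1}|g(n)-1|\xrightarrow[k\to\infty]{}0 .
\end{equation}
It holds whenever $g(n)\to1$. It continues to hold if such a $g$ is modified on the perfect squares, say, within fixed positive bounds.

\subsection{The fluid equation}

For $\theta\in\R^V$ let
\[
A\theta(j)=\sum_{i\in V}\big[\theta(i)r(i,j)-\theta(j)r(j,i)\big].
\]
Set $\mathcal H(z)=\{1\}$ for $z>0$ and $\mathcal H(0)=[0,1]$. A Lipschitz path $\zeta:\R_+\to\R_+^V$ solves the \emph{fluid equation} if there is a measurable $\varphi$ such that
\begin{equation}\label{FE}
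\dot\zeta_t=A\varphi_t,\qquad \varphi_t(i)\in\mathcal H(\zeta_t(i)),\qquad\text{for all $i\in V$ and a.e. $t$.}
\end{equation}

\begin{proposition}\label{wellposed}
For each $x\in\R_+^V$ the fluid equation has a unique solution $\zeta^x$ starting at $x$. It satisfies $\|\zeta^x_t-\zeta^y_t\|\le\|x-y\|$ and $\zeta^{cx}_{ct}=c\,\zeta^x_t$ for $c>0$. If $\|x\|=1$, then $\zeta^x$ is the piecewise linear path of \cite[\S~2.4]{ABCJ}.
\end{proposition}

\subsection{The fluid limit}

We measure the error of the fluid approximation by
\[
\mathcal E(t)=\sup\ \frac1{t\,|V|}\sum_{i\in V}\E_\eta\Big[\sup_{s\le t}\big|\eta_s(i)-\zeta^\eta_s(i)\big|\Big],
\]
where the first supremum runs over all normalized networks $(V,r)$ and all $\eta\in\N_0^V$.

\begin{theorem}\label{main}
We have $\lim_{t\to\infty}\mathcal E(t)=0$ if and only if \eqref{G} holds. In that case, for every $\eps>0$ there are $c,t_0>0$, depending only on $g$ and $\eps$, such that
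\begin{equation}\label{expbound}
\P_\eta\Big(\sup_{s\le t}\|\eta_s-\zeta^\eta_s\|>\eps\,t\,|V|\Big)\le e^{-ct}
\end{equation}
for all $t\ge t_0$, all normalized networks and all $\eta$.
\end{theorem}

The next statement is immediate from \eqref{expbound} and Proposition \ref{wellposed}. Part $(b)$ contains the main theorem of \cite{ABCJ}.

\begin{corollary}
Assume \eqref{G} and let $T,\eps>0$. Let $\eta^N$ be configurations with $N$ particles on networks $(V_N,r_N)$. The following bounds hold for some $c>0$ and all large $N$.
\begin{itemize}
\item[$(a)$] If the networks are normalized and $a_N=N/|V_N|\to\infty$, then
\[
\P_{\eta^N}\Big(\sup_{t\le T}\tfrac1N\big\|\eta_{a_Nt}-\zeta^{\eta^N}_{a_Nt}\big\|>\eps\Big)\le e^{-ca_N}.
\]
\item[$(b)$] If the network is fixed and $\eta^N/N\to u$, then
\[
\P_{\eta^N}\Big(\sup_{t\le T}\big\|\tfrac1N\eta_{Nt}-\zeta^u_t\big\|>\eps\Big)\le e^{-cN}.
\]
\end{itemize}
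\end{corollary}

The hypothesis $a_N\to\infty$ cannot be dropped. On a directed cycle with rates $1/2$ and $a$ particles on every site, the fluid path is constant. Yet, by time $a$, a given site has lost one particle and gained none with a probability that is bounded below uniformly in the length of the cycle.

\subsection{Bounded densities and diffusive times}

Assume now that $g(n)\to1$. Put $W(0)=1$ and $W(n)=g(1)\cdots g(n)$. The series $Z(\lambda)=\sum_n\lambda^n/W(n)$ has radius of convergence one. When $Z(\lambda)<\infty$, let
\[
\nu_\lambda(n)=\frac{\lambda^n}{Z(\lambda)W(n)},\qquad R(\lambda)=\sum_nn\,\nu_\lambda(n).
\]
The function $R$ is continuous and strictly increasing on $[0,1)$, and the critical density is $\rho_c=R(1-)\in(0,\infty]$. Define $\Phi=R^{-1}$ on $[0,\rho_c)$ and $\Phi=1$ on $[\rho_c,\infty)$. Then $\Phi$ is continuous and nondecreasing, $\Phi(z)\to1$ as $z\to\infty$, and $\Phi(R(\lambda))=\lambda$ whenever $R(\lambda)<\infty$.

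Let $V=\T^d_L=(\Z/L\Z)^d$, $L\ge3$, with $r(i,j)=1$ for nearest neighbours and $r(i,j)=0$ otherwise. Let $a_L\ge1$ be the scale of the density, and set
\[
\rho^L_t(y)=\frac1{a_L}\,\eta_{a_LL^2t}(\lfloor Ly\rfloor),\qquad y\in\T^d=(\R/\Z)^d .
\]
We consider two regimes, with their limit equations:
\begin{equation}\label{PDE}
\partial_t\rho=\Delta\varphi,\qquad\text{where}\quad
\begin{cases}
\varphi=\Phi(\rho)&\text{if }a_L\equiv1,\\
\varphi\in\mathcal H(\rho)&\text{if }a_L\to\infty .
\end{cases}
\end{equation}
A \emph{weak solution} is a bounded measurable $\rho\ge0$ for which there is a measurable $\varphi$, related to $\rho$ almost everywhere as in \eqref{PDE}, such that
\[
\int\rho_tf=\int\rho_0f+\int_0^t\!\!\int\varphi_s\,\Delta f\,ds\qquad\text{for all $t\ge0$ and $f\in C^\infty(\T^d)$.}
\]
We use the norm $\|f\|^2_{H^{-1}}=|\hat f(0)|^2+\sum_{k\ne0}|\hat f(k)|^2/|k|^2$.

\begin{theorem}\label{hydro}
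Assume that $g(n)\to1$, and let $\rho_0\in L^\infty(\T^d)$ be nonnegative. In both regimes, \eqref{PDE} has a unique weak solution $\rho$ starting at $\rho_0$. If $\|\rho^L_0-\rho_0\|_{H^{-1}}\to0$ in probability, then for every $t\ge0$,
\[
\|\rho^L_t-\rho_t\|_{H^{-1}}\to0\qquad\text{in probability.}
\]
\end{theorem}

\begin{remark}
By compactness of the embedding $L^2\subset H^{-1}$, the hypothesis holds if $\rho^L_0\to\rho_0$ weakly in probability and $\|\rho_0^L\|_{L^2}$ is bounded in probability. For $d=1$ weak convergence alone is enough, since bounded sets of measures are relatively compact in $H^{-1}(\T)$.

For $d\ge3$ weak convergence is not enough. Take $a_L\equiv1$ and a non-constant $\rho_0<\rho_c$, and approximate it weakly by configurations supported on $o(L^{d-2})$ sites. Only $o(L^d)$ particles leave these sites by time $L^2t$. The profile is therefore frozen, while $\rho_t$ is not.
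\end{remark}

\section{Characterization of the fluid limit}\label{charac}

We begin with a stability estimate whose constants do not depend on the network.

\begin{lemma}\label{stab}
Let $x,y$ be Lipschitz paths in $\R^V$. Let $\varphi,\psi$ be bounded measurable paths such that $(x_s(i)-y_s(i))(\varphi_s(i)-\psi_s(i))\ge0$ for all $i$ and a.e. $s$. Then
\[
\|x_t-y_t\|\le\|x_0-y_0\|+\int_0^t\big(\|\dot x_s-A\varphi_s\|+\|\dot y_s-A\psi_s\|\big)\,ds .
\]
\end{lemma}

\begin{proof}
Let $f=x-y$ and $\chi=\varphi-\psi$. Let $\sigma_s(i)$ be the sign of $f_s(i)$ if $f_s(i)\ne0$, and the sign of $\chi_s(i)$ otherwise. Since $\dot f_s(i)=0$ a.e. on $\{f_s(i)=0\}$, we have $\frac d{ds}\|f_s\|=\sum_i\sigma_s(i)\dot f_s(i)$ a.e. By hypothesis $\sigma_s(i)\chi_s(i)=|\chi_s(i)|$, so
\[
\sum_i\sigma_s(i)\,A\chi_s(i)=\sum_{i,j}r(i,j)\,\chi_s(i)\big[\sigma_s(j)-\sigma_s(i)\big]\le0 .
\]
It remains to subtract this inequality and integrate.
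\end{proof}

\begin{proof}[Proof of Proposition \ref{wellposed}]
Uniqueness and the contraction property follow from Lemma \ref{stab}, and the scaling property follows from uniqueness.

For existence, solve $\dot\zeta^\delta=A\varphi^\delta$ with $\varphi^\delta(i)=\min\{\zeta^\delta(i)^+/\delta,1\}$. These paths are nonnegative and uniformly Lipschitz. Along a sequence $\delta\to0$, $\zeta^\delta\to\zeta$ locally uniformly and $\varphi^\delta\to\varphi$ weakly-$*$. Clearly $\varphi(i)=1$ a.e. on $\{\zeta(i)>0\}$, so \eqref{FE} holds. Irreducibility has not been used so far.

Let $\|x\|=1$, $r(i)=\sum_jr(i,j)$ and $w_i=e_i-\sum_jr(i,j)e_j/r(i)$. Then
\[
\zeta^x_t=x+tA\one+\sum_iy_t(i)\,w_i,\qquad y_t(i)=r(i)\int_0^t(1-\varphi_s(i))\,ds .
\]
Here $y(i)$ is nondecreasing and grows only when $\zeta^x(i)=0$. Thus $(\zeta^x,y)$ solves the oblique reflection problem with input $x+tA\one$. By \cite[Propositions 2.14 and 2.15]{ABCJ}, this problem has a unique solution, whose first component is the piecewise linear path constructed there.
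\end{proof}

\section{Entropy estimates}\label{entropy}

In this section and the next we assume \eqref{G}, and fix $G\ge2$ such that $1/G\le g(n)\le G$ for $n\ge1$. The letter $C$ denotes constants that depend only on $G$. Put $b(n)=|g(n)-1|$. Then $b(0)=1$, $b\le G$, and $|\log g(n)|\le Gb(n)$ for $n\ge1$. For every set $I\subset\N_0$ of consecutive integers and every $k\ge1$,
\begin{equation}\label{cover}
\sum_{n\in I}b(n)\le(|I|+k)\,\beta(k).
\end{equation}
In a normalized network we have $\|A\theta\|\le2\|\theta\|$ and $|A\theta(j)|\le\max_i|\theta(i)|$. The number $J$ of jumps into or out of a given site during a time interval of length $K\ge1$ is dominated by a Poisson variable of mean $GK$. Hence
\begin{equation}\label{jumps}
\E J\le GK,\qquad \E J^2\le2G^2K^2 .
\end{equation}

\subsection{Entropy production}

Let $\Omega_N$ be the set of configurations with $N$ particles. For a probability $P$ on $\Omega_N$, $N\ge1$, and $i\in V$, define
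\[
Q_i(\xi)=P(\xi+e_i)\,g(\xi(i)+1),\quad\xi\in\Omega_{N-1},\qquad\qquad
\theta(i)=\sum_\xi Q_i(\xi)=E_P\big[g(\eta(i))\big].
\]
If $P$ has full support, let $q_i=Q_i/\theta(i)$. This is the law of the other particles at the moment of a jump from $i$. As above $W(n)=g(1)\cdots g(n)$, and we write $W(\eta)=\prod_iW(\eta(i))$.

\begin{lemma}\label{prod}
On any network, let $P_s$ be the law of $\eta_s$ started from $x\in\Omega_N$, and let $Q_{s,i}$ be the associated measures. Put $U_s=\sum_\eta P_s(\eta)\log\big(P_s(\eta)W(\eta)\big)$. Then
\[
U_0-U_K=\int_0^K\sum_{i,j}r(i,j)\sum_\xi Q_{s,i}(\xi)\log\frac{Q_{s,i}(\xi)}{Q_{s,j}(\xi)}\,ds .
\]
\end{lemma}

\begin{proof}
The function $U$ is continuous. For $s>0$ the law $P_s$ has full support, and the forward equation gives $\dot U_s=\sum_\eta P_s(\eta)\,\mathcal L[\log(P_sW)](\eta)$. In the terms for jumps from $i$, write $\eta=\xi+e_i$, and use $P_s(\xi+e_l)W(\xi+e_l)=Q_{s,l}(\xi)W(\xi)$ for $l=i$ and $l=j$.
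\end{proof}

\subsection{Comparison of emission rates}

The next lemma says that a site cannot emit faster than a well-occupied site with which it is in equilibrium.

\begin{lemma}\label{compare}
For every $\eps>0$ there are $k\in\N$ and $\delta>0$, depending only on $g$ and $\eps$, with the following property. If $P$ has full support, $P(\eta(i)\ge k)\ge\frac12$ and $\|q_i-q_j\|\le\delta$, then $\theta(j)\le(1+\eps)\,\theta(i)$.
\end{lemma}

\begin{proof}
Let $i\neq j$ and $\kappa=\theta(j)/\theta(i)$. Since $\theta(i)\ge1/(2G)$, we have $\kappa\le2G^2$. For $\eta(i)\ge1$ put $T\eta=\eta-e_i+e_j$. By the definition of $q_i$ and $q_j$,
\[
P(T\eta)=m(\eta)P(\eta)+e(\eta),\qquad
m(\eta)=\frac{\kappa\,g(\eta(i))}{g(\eta(j)+1)},\qquad
e(\eta)=\frac{\theta(j)\,(q_j-q_i)(\eta-e_i)}{g(\eta(j)+1)} .
\]
Here $m\le2G^4$ and $\|e\|\le G^2\delta$. If $\eta(i)\ge k$, then $\prod_{l<k}m(T^l\eta)\ge\kappa^ke^{-2Gk\beta(k)}$. Iterate the identity $k$ times and sum over such $\eta$. Since $T$ is injective, we obtain
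\[
1\ge\tfrac12\,\kappa^ke^{-2Gk\beta(k)}-k\,(2G^4)^kG^2\delta .
\]
Choose $k$ so that $4^{1/k}e^{2G\beta(k)}\le1+\eps$, and then $\delta$ so that the last term is at most one.
\end{proof}

\subsection{The mean velocity in a time window}

For $K\in\N$ define
\[
B(z)=B_K(z)=\max_{n\in\N_0}\Big(b(n)-\frac{|z-n|}{K^2}\Big)^+,\qquad
h=\frac{K^2}6,\qquad
\omega(K)=\beta(K)+\frac{\log(1+2K)}K .
\]
The function $B$ is $K^{-2}$-Lipschitz, $b\le B\le G$ on $\N_0$, and $B\ge\frac12$ on $[0,3h]$. It is small at levels that are far from zero and from all the levels where $g$ is not close to one. Given a configuration $x$, let
\[
u=\frac1K\,\E_x[\eta_K-x],\qquad
\gamma=\omega(K)+\frac1{|V|}\sum_i|u(i)|\,B(x(i)).
\]
We show that if $\gamma$ is small, then $u$ is close to a velocity allowed by the fluid equation.

\begin{proposition}\label{window}
For every $\eps\in(0,1)$ there is $C_\eps$, depending only on $g$ and $\eps$, with the following property. For every $K\ge C_\eps$, every normalized network and every $x$, there is $\varphi\in[0,1]^V$, equal to one on $\Lambda=\{i:x(i)>h\}$, such that
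\[
\|u-A\varphi\|\le|V|\,\big(C\eps+C_\eps\gamma^{1/4}\big).
\]
\end{proposition}

\begin{proof}
We may assume $x\ne0$. Let $\theta$ and $q_i$ be associated with $P=\frac1K\int_0^KP_s\,ds$. Dynkin's formula gives $u=A\theta$. Hence $|u|\le G$ and $1/K\le\gamma\le C$. By \eqref{jumps} and the Lipschitz property of $B$, we have $|\theta(i)-1|\le B(x(i))+G/K$. Therefore
\begin{equation}\label{small}
\sum_i|u(i)|\,|\theta(i)-1|\le C\gamma|V|,\qquad\sum_{i\notin\Lambda}|u(i)|\le2\gamma|V| .
\end{equation}

\smallskip\noindent\emph{Step 1: the laws $q_i$ vary little along edges.}
Let $D$ denote relative entropy. By Lemma \ref{prod} and the convexity of $(p,p')\mapsto p\log(p/p')$,
\begin{equation}\label{logsum}
\begin{aligned}
\frac{U_0-U_K}K&\ge\sum_{i,j}r(i,j)\,\theta(i)\Big[D(q_i|q_j)+\log\frac{\theta(i)}{\theta(j)}\Big]\\
&=\sum_{i,j}r(i,j)\,\theta(i)\,D(q_i|q_j)-\sum_ju(j)\log\theta(j).
\end{aligned}
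\end{equation}
The difference $U_0-U_K$ is the Shannon entropy of $\eta_K$ plus $\E_x\log\big(W(x)/W(\eta_K)\big)$. Comparing the law of $\eta_K(i)-x(i)$ with the weights $e^{-|z|/K}$, $z\in\Z$, we see that its entropy is at most $G+\log(1+2K)$. By \eqref{cover} and \eqref{jumps}, the second term is at most $C|V|K\beta(K)$. So the left side of \eqref{logsum} is at most $C|V|\omega(K)$.

Next we claim that
\[
u(j)\log\theta(j)\le C\big(|u(j)|\,|\theta(j)-1|\big)^{1/2}.
\]
This is clear if $\theta(j)\ge\frac12$, and also if $\theta(j)<\frac12$ and $u(j)\ge0$. In the remaining case $|u(j)|\le\theta(j)$, because $u=A\theta$. The left side is then at most $|u(j)|^{1/2}\theta(j)^{1/2}|\log\theta(j)|\le|u(j)|^{1/2}$, and the claim follows as $|\theta(j)-1|>\frac12$.

With \eqref{small}, we conclude that $\sum_{i,j}r(i,j)\theta(i)D(q_i|q_j)\le C|V|\gamma^{1/2}$. The inequalities of Pinsker and Cauchy--Schwarz now give
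\begin{equation}\label{edges}
\sum_{i,j}r(i,j)\,\theta(i)\,\|q_i-q_j\|\le C|V|\gamma^{1/4}.
\end{equation}

\smallskip\noindent\emph{Step 2: construction of $\varphi$.}
Take $k$ and $\delta$ from Lemma \ref{compare}. If $K$ is large, then by \eqref{jumps} every $i\in\Lambda$ satisfies $P(\eta(i)\ge k)\ge\frac12$, and hence $\theta(i)\ge1/(2G)$. Define
\[
c(j)=\max_{i\in\Lambda}\ \frac1{\theta(i)}\Big(1-\frac{\|q_i-q_j\|}\delta\Big)^+,\qquad
\varphi(j)=\min\{c(j)\theta(j),1\},
\]
with $c=0$ if $\Lambda$ is empty. Then $0\le c\le2G$ and $|c(i)-c(j)|\le(2G/\delta)\|q_i-q_j\|$. Lemma \ref{compare} gives $c\theta\le1+\eps$ everywhere, and the choice $i=j$ gives $c\theta\ge1$ on $\Lambda$. Thus $\varphi=1$ on $\Lambda$, and $\|A\varphi-A(c\theta)\|\le2\eps|V|$. Moreover
\[
A(c\theta)(j)-u(j)=(c(j)-1)\,u(j)+\sum_ir(i,j)\,\theta(i)\,[c(i)-c(j)].
\]
By \eqref{edges}, the last term has norm at most $(C/\delta)|V|\gamma^{1/4}$. We have $|c(j)-1|\le2G(\eps+|\theta(j)-1|)$ for $j\in\Lambda$, and $|c(j)-1|\le2G$ for $j\notin\Lambda$. So by \eqref{small} the first term has norm at most $C|V|(\eps+\gamma)$.
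\end{proof}

\section{Fluid limit for the zero-range process}\label{fluid}

We prove that \eqref{G} implies the conclusions of Theorem \ref{main}. Write $\zeta=\zeta^{\eta_0}$, and note that $|\dot\zeta(i)|\le1$. Limits are taken as $t\to\infty$, and all error terms are uniform over normalized networks and initial configurations. We first show that
\begin{equation}\label{fixedtime}
\E\|\eta_t-\zeta_t\|=o(t)\,|V| .
\end{equation}

\subsection{Choice of the window}

Fix integers $2=K_1<K_2<\cdots$ such that
\[
K_a\text{ divides }K_{a+1},\qquad K_{a+1}\ge K_a^2,\qquad\beta(K_{a+1})\le K_a^{-3}.
\]
Let $m$ be the largest integer with $K_{2m}\le\sqrt t$, so that $m\to\infty$. Changing $t$ by at most $\sqrt t$ does not affect \eqref{fixedtime}, so we assume that $K_{2m}$ divides $t$. For a random function $F$ of time and site, put
\[
\langle F\rangle=\frac1{t|V|}\sum_i\int_0^t\E F_s(i)\,ds .
\]
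Let $v^{(a)}$ be the derivative of the linear interpolation of $\eta$ at the multiples of $K_a$. Then $v^{(a+1)}$ is the average of $v^{(a)}$ over time intervals of length $K_{a+1}$, so
\[
\langle(v^{(a)}-v^{(a+1)})^2\rangle=\langle(v^{(a)})^2\rangle-\langle(v^{(a+1)})^2\rangle .
\]
By \eqref{jumps}, the sum of these terms over $m\le a<2m$ is at most $2G^2$. We choose an $a$ in this range whose term is at most $2G^2/m$, and write $K=K_a$, $K'=K_{a+1}$, $v=v^{(a)}$, $\bar v=v^{(a+1)}$. Then
\begin{equation}\label{scale}
K\to\infty,\qquad\langle|v-\bar v|\rangle\to0 .
\end{equation}

We call the intervals $[kK,(k+1)K)$ \emph{windows} and the intervals $[lK',(l+1)K')$ \emph{blocks}. Let $x_k=\eta_{kK}$, let $v_k,\bar v_k$ be the values of $v,\bar v$ on the $k$-th window, and let $u_k=\E[v_k|\mathcal F_{kK}]$. Sequences indexed by $k$ are regarded as step functions of time.

\begin{lemma}\label{predict}
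We have $\langle|v-u|\rangle\to0$ and $\langle|u|B(x)\rangle\le\langle|v|B(x)\rangle\to0$.
\end{lemma}

\begin{proof}
We omit the site from the notation. Suppose the $k$-th window is not the first of its block. Then $\bar v_k=\bar v_{k-1}$, and $v_{k-1}$ is $\mathcal F_{kK}$-measurable, so
\[
\E|v_k-u_k|\le2\,\E|v_k-v_{k-1}|\le2\,\E|v_k-\bar v_k|+2\,\E|v_{k-1}-\bar v_{k-1}| .
\]
The first windows of the blocks form a fraction at most $1/K$ of all windows. Hence $\langle|v-u|\rangle\le4\langle|v-\bar v|\rangle+C/K$, which tends to zero by \eqref{scale}.

The inequality in the statement holds because $x_k$ is $\mathcal F_{kK}$-measurable. To prove the last limit, let $F$ be a primitive of $B$. By the Lipschitz property of $B$,
\[
\big|Kv_kB(x_k)-F(x_{k+1})+F(x_k)\big|\le v_k^2/2 .
\]
Consider a block during which the occupation goes from $y$ to $y'$, and let $\sigma$ be the sign of $\bar v$ on it. Since $|v_k|\le\sigma v_k+2|v_k-\bar v_k|$, summing over the windows of the block gives
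\[
K\sum_k|v_k|B(x_k)\le|F(y')-F(y)|+\sum_k\big(v_k^2/2+2GK|v_k-\bar v_k|\big).
\]
We have $B(z)\le\sum_nb(n)\one\{|z-n|\le GK^2\}$. So \eqref{cover} yields
\[
|F(y')-F(y)|\le2GK^2\beta(K')\,\big(|y'-y|+2GK^2+1+K'\big).
\]
By \eqref{jumps} and the choice of the scales, the right side has mean at most $CK'/K$. Therefore $\langle|v|B(x)\rangle\le C/K+C\langle|v-\bar v|\rangle\to0$.
\end{proof}

\subsection{Convergence at a fixed time}

Fix $\eps\in(0,1)$. Let $\varphi_k$ be the vector given by Proposition \ref{window} for the configuration $x_k$. By the Markov property, Jensen's inequality and Lemma \ref{predict},
\begin{equation}\label{drift}
\langle|v-A\varphi|\rangle\le\langle|v-u|\rangle+C\eps+C_\eps\big(\omega(K)+\langle|u|B(x)\rangle\big)^{1/4}\le C\eps+o(1).
\end{equation}

Let $X$ be the linear interpolation of the $x_k$, so that $\dot X=v$, and let $Y_s(i)=(X_s(i)-2h)^+$. Let $\chi_k(i)$ be the indicator of the event $K|v_k(i)|>h$. By \eqref{jumps}, both $\langle\chi\rangle$ and $\langle|v|\chi\rangle$ are at most $C/K$. Put $\psi=\max\{\varphi,\chi\}$.

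If $Y_s(i)>0$ at some time of the $k$-th window, then $x_k(i)>h$ or $\chi_k(i)=1$. Hence $\psi_s(i)\in\mathcal H(Y_s(i))$ at all times. Also $|\dot Y-v|\le|v|$, with $\dot Y_s(i)=v_k(i)$ when $x_k(i)>3h$ and $\chi_k(i)=0$. Since $B\ge\frac12$ on $[0,3h]$, this gives
\[
\langle|\dot Y-A\psi|\rangle\le2\langle|v|B(x)\rangle+\langle|v|\chi\rangle+\langle|v-A\varphi|\rangle+2\langle\chi\rangle\le C\eps+o(1),
\]
by Lemma \ref{predict} and \eqref{drift}. We apply Lemma \ref{stab} to $Y$ and $\zeta$. As $\|Y-X\|\le2h|V|$ and $h\le K'=o(t)$, we obtain $\E\|\eta_t-\zeta_t\|\le(C\eps+o(1))\,t|V|$. This proves \eqref{fixedtime}.

\subsection{Uniform and exponential bounds}

Split $[0,t]$ into $p$ equal intervals, with $p$ fixed, and let $J_l(i)$ be the number of jumps at $i$ during the $l$-th one. Then
\[
\sup_{s\le t}|\eta_s(i)-\zeta_s(i)|\le\sum_{l<p}|\eta_{lt/p}(i)-\zeta_{lt/p}(i)|+\Big(\sum_lJ_l(i)^2\Big)^{1/2}+\frac tp .
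\]
By \eqref{fixedtime} and \eqref{jumps}, $\limsup\mathcal E(t)\le C/\sqrt p$. Hence $\mathcal E(t)\to0$.

To prove \eqref{expbound}, choose $\tau\ge1$ with $\mathcal E(\tau)\le\eps/4$, and let
\[
S_k=\frac1{\tau|V|}\,\sup_{s\le\tau}\big\|\eta_{k\tau+s}-\zeta_s^{\eta_{k\tau}}\big\| .
\]
By uniqueness and contraction for the fluid equation, $\sup_{s\le p\tau}\|\eta_s-\zeta_s\|\le\tau|V|\sum_{k<p}S_k$. We have $\E[S_k|\mathcal F_{k\tau}]\le\eps/4$. Also $S_k\le1+2J/(\tau|V|)$, where the total number $J$ of jumps in the interval is conditionally dominated by a Poisson variable of mean $G\tau|V|/2$. Thus $\E[e^{S_k}|\mathcal F_{k\tau}]\le e^{1+2G}$.

Now $e^{\alpha S}\le1+\alpha S+\alpha^2e^S$ for $S\ge0$ and $\alpha\in(0,1]$. So for some $\alpha>0$ depending only on $G$ and $\eps$, we have $\E[e^{\alpha S_k}|\mathcal F_{k\tau}]\le e^{3\alpha\eps/8}$. It follows that
\[
\P\Big(\sum_{k<p}S_k>\frac{\eps p}2\Big)\le e^{-\alpha\eps p/8}.
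\]
Taking $p=\lceil t/\tau\rceil\le2t/\tau$ for $t\ge\tau$ gives \eqref{expbound}. \qed

\section{Necessity of the condition on the rates}\label{necessity}

Assume that $\mathcal E(t)\to0$. For given $V$, $\eta$ and $t$, the law of $\eta_t$ depends continuously on $r$. So does $\zeta^\eta_t$, by Lemma \ref{stab}. Approximating $r$ by irreducible rates and changing the time scale, we get
\begin{equation}\label{star}
\sup_\eta\,\E_\eta\|\eta_t-\zeta^\eta_t\|=o(t)
\end{equation}
for every fixed $V$ and $r$, irreducible or not.

We apply this to the graph with \emph{sources} $1,\dots,M$, $M\ge2$, a \emph{hub} $0$ and a \emph{sink} $\partial$. The only non-zero rates are $r(l,0)=r(0,\partial)=1$, $1\le l\le M$. The sources evolve as independent pure death chains with rates $g$. If each starts with at least $t$ particles, then up to time $t$ the fluid path has velocity $-1$ at the sources, $M-1$ at the hub and $1$ at the sink. Below, $t$ is an integer.

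\subsection{Boundedness}

Take $M=2$, and fix $t\ge2$ such that the left side of \eqref{star} is at most $t/4$. Suppose that $g(n)\to0$ along a subsequence. A source started at such a level $n$ does not move before time $t$, with probability tending to one. Its error is then $t$, a contradiction.

Suppose that $g(n)\to\infty$ along a subsequence. Start both sources at $t$ and the hub at $n-1$. The hub receives at most $2t$ particles, at a rate at most $\kappa=2\max_{m\le t}g(m)$. Before exceeding $n$ it visits $n$ at most $2t$ times, and each visit ends with an upward jump with probability at most $\kappa/g(n)$. So $\eta_t(0)\le n$ with probability tending to one, while the fluid value is $n-1+t$. This is again a contradiction. Hence $1/G\le g(n)\le G$ for some $G$ and all $n\ge1$.

\subsection{Averages of $1/g$}

Let $F(n)=\sum_{m=1}^n1/g(m)$. The generator maps $F(\eta(1))$ to $-\one\{\eta(1)\ge1\}$. Start the sources at $n\ge2t$. By \eqref{star}, $\E|\eta_t(1)-(n-t)|=o(t)$, and in particular $\P(\eta_t(1)=0)\to0$. Dynkin's formula gives $F(n)-\E F(\eta_t(1))=t+o(t)$. Since $F$ is Lipschitz, $F(n)-F(n-t)=t+o(t)$ uniformly in $n\ge2t$. Cutting a long interval into pieces of length $t$, we conclude that
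\begin{equation}\label{harm}
\lim_{k\to\infty}\ \sup_{m\ge1}\Big|\frac1k\sum_{n=m}^{m+k-1}\frac1{g(n)}-1\Big|=0 .
\end{equation}

\subsection{Averages of $g$}

Fix $M$ and $t$. By \eqref{harm} we can choose $n_0$ such that $Z_0=\sum_{n=t}^{n_0}1/g(n)$ satisfies $n_0/Z_0\le1+1/M$. Start the hub at $m$, the sink at $0$, and the sources independently with law $1/(Z_0g(n))$, $t\le n\le n_0$.

The numbers $y_s(n)=g(n)\P(\eta_s(1)=n)$ solve $\dot y_s(n)=g(n)[y_s(n+1)-y_s(n)]$. They therefore remain at most $1/Z_0$, and $\E g(\eta_s(1))\le n_0/Z_0$. So the arrival rate at the hub, $\alpha_s=\sum_{l=1}^Mg(\eta_s(l))$, has mean at most $M+1$ and standard deviation at most $G\sqrt M$.

Let $\tilde F(n)=\sum_{n'<n}g(n')$. Departures from the hub do not increase $\tilde F(\eta(0))$, so
\[
\E\tilde F(\eta_t(0))-\tilde F(m)\le\int_0^t\E\big[\alpha_s\,g(\eta_s(0))\big]\,ds
\le(M+1)\int_0^t\E g(\eta_s(0))\,ds+G^2\sqrt M\,t .
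\]
The last integral equals $\E\eta_t(\partial)$, which is $t+o(t)$ by \eqref{star}. Using \eqref{star} at the hub as well, we obtain, uniformly in $m$,
\[
\tilde F\big(m+(M-1)t\big)-\tilde F(m)\le\big(M+1+G^2\sqrt M\big)\,t+o(t).
\]
Divide by $(M-1)t$, and let $t\to\infty$ and then $M\to\infty$. This shows that the average of $g$ over $k$ consecutive integers is at most $1+o(1)$ as $k\to\infty$, uniformly in their position. By \eqref{harm}, the averages of $g+1/g-2=(g-1)^2/g$ over $k$ consecutive positive integers then tend to zero uniformly. The Cauchy--Schwarz inequality gives $\beta(k)\to0$. This completes the proof of Theorem \ref{main}. \qed

\section{Hydrodynamic limit}\label{hydrosec}

We now assume that $g(n)\to1$ and prove Theorem \ref{hydro}. We keep the notation $G$, $Q_i$, $U_s$ of \S~\ref{entropy}. On the discrete torus, $A$ is the lattice Laplacian.

\subsection{A one-site inequality}

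For $n\in\N_0$ and $z\ge0$ let
\[
\Psi(n,z)=(n-z)\big(g(n)-\Phi(z)\big)-g(n).
\]
Under $\nu_\lambda$, the means of $g(n)$ and $(n-1)g(n)$ are $\lambda$ and $\lambda R(\lambda)$. Hence, if $R(\lambda)<\infty$,
\begin{equation}\label{mono}
\sum_n\nu_\lambda(n)\Psi(n,z)=\big(R(\lambda)-z\big)\big(\lambda-\Phi(z)\big)\ge0 .
\end{equation}
Since $g(n)\to1\ge\Phi(z)$, for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{coercive}
\Psi(n,z)+\eps n\ge\frac{\eps n}2-C_\eps+z\big(\Phi(z)-g(n)\big)\qquad\text{for all }n,z .
\end{equation}
This bound takes care of the condensed mass, and replaces uniform integrability. The next lemma is the only form of the one-block estimate that we need.

\begin{lemma}\label{oneblock}
For every $\eps>0$ there is $\ell\in\N$ with the following property. Let $P$ be a probability on $\Omega_N$, for any $V$ and $N\ge1$, and let $i\in V$. If there are $\ell$ sites $j\ne i$ with $\|Q_j-Q_i\|\le1/\ell$, then
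\[
E_P\Psi(\eta(i),z)\ge-\eps\,\big(1+z+E_P\eta(i)\big)\qquad\text{for all }z\ge0 .
\]
\end{lemma}

\begin{proof}
Suppose not. Then for each $\ell$ there are $P_\ell$, a site $i$, a set $\Lambda_\ell\not\ni i$ of $\ell$ sites as in the statement, and $z_\ell\ge0$, such that
\begin{equation}\label{contra}
E_{P_\ell}\big[\Psi(\eta(i),z_\ell)+\eps\eta(i)\big]<-\eps(1+z_\ell).
\end{equation}
Let $\bar g(\eta)=\ell^{-1}\sum_{j\in\Lambda_\ell}g(\eta(j))$. Along a subsequence, $z_\ell\to z\in[0,\infty]$, and for each $n$ the measures $P_\ell(\eta(i)=n,\ \bar g\in d\lambda)$ converge weakly to a measure $p_n$ on $[0,G]$.

Let $F$ be a Lipschitz function on $[0,G]$, and $f(\xi)=\one\{\xi(i)=n\}F(\bar g(\xi))$. Removing a particle from $i$ leaves $\bar g$ unchanged, and removing one from $j\in\Lambda_\ell$ changes it by at most $G/\ell$. Hence
\begin{align*}
\sum_\xi Q_i(\xi)f(\xi)&=g(n+1)\,E_{P_\ell}\big[\one\{\eta(i)=n+1\}F(\bar g)\big],\\
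\frac1\ell\sum_{j\in\Lambda_\ell}\sum_\xi Q_j(\xi)f(\xi)&=E_{P_\ell}\big[\one\{\eta(i)=n\}\,\bar g\,F(\bar g)\big]+O(1/\ell).
\end{align*}
The left sides differ by $O(1/\ell)$. So $g(n+1)\,p_{n+1}(d\lambda)=\lambda\,p_n(d\lambda)$, that is, $p_n(d\lambda)=\lambda^np_0(d\lambda)/W(n)$. The measure $\mu=\sum_np_n=Z(\lambda)p_0$ has mass at most one, so it is carried by $\{Z<\infty\}\subset[0,1]$. We have shown that
\[
p(n):=\lim_\ell P_\ell(\eta(i)=n)=\int\nu_\lambda(n)\,\mu(d\lambda).
\]

Suppose that $z<\infty$. By \eqref{coercive}, $\Psi(n,z_\ell)+\eps n\ge0$ for all $n$ beyond a level that does not depend on $\ell$. Fatou's lemma and \eqref{contra} give $\sum_np(n)[\Psi(n,z)+\eps n]\le-\eps$. But $\Psi(n,z)+\eps n$ is bounded below in $n$, and its mean under each $\nu_\lambda$ is nonnegative. This follows from \eqref{mono} if $R(\lambda)<\infty$, and from \eqref{coercive} otherwise. We have reached a contradiction.

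Suppose that $z=\infty$. Then $\Phi(z_\ell)\to1$. Dividing \eqref{contra} by $z_\ell$ and using \eqref{coercive}, we get $\limsup E_{P_\ell}[1-g(\eta(i))]\le-\eps$. However, $1-g$ vanishes at infinity, so this expectation converges to
\[
\sum_np(n)\big(1-g(n)\big)=\int(1-\lambda)\,\mu(d\lambda)\ge0 ,
\]
which is again a contradiction.
\end{proof}

\subsection{The discrete equation}

Let $z_0(i)$ be $a_L$ times the average of $\rho_0$ over the cell $\{y:\lfloor Ly\rfloor=i\}$, and let $z_s$ solve
\[
\dot z_s=A\,\Phi(z_s).
\]
A solution exists by Peano's theorem, with $\Phi=0$ on $(-\infty,0)$, and it is unique by Lemma \ref{stab}. Since $\Phi$ is nondecreasing, $\dot z_s(i)\le0$ at a maximum of $z_s$ and $\dot z_s(i)\ge0$ at a minimum. Hence $0\le z_s\le a_L\|\rho_0\|_\infty$. Put $z^L_t(y)=a_L^{-1}z_{a_LL^2t}(\lfloor Ly\rfloor)$.

\begin{lemma}\label{scheme}
Equation \eqref{PDE} has a unique weak solution $\rho$ starting at $\rho_0$, and $z^L_t\to\rho_t$ in $L^2(\T^d)$ for every $t\ge0$.
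\end{lemma}

\begin{proof}
Let $(\rho,\varphi)$ and $(\rho',\varphi')$ be two solutions, and let $f=\rho-\rho'$, $\chi=\varphi-\varphi'$. Then $\hat f_t(k)=-4\pi^2|k|^2\int_0^t\hat\chi_s(k)\,ds$. Parseval's identity and monotonicity give $\|f_t\|_{H^{-1}}^2=-8\pi^2\int_0^t\!\int f_s\chi_s\,ds\le0$. This proves uniqueness.

By Lemma \ref{stab} and translation invariance, for $y\in L^{-1}\Z^d$,
\[
\|z^L_t(\cdot+y)-z^L_t\|_{L^1}\le\|z^L_0(\cdot+y)-z^L_0\|_{L^1}\le\|\rho_0(\cdot+y)-\rho_0\|_{L^1}.
\]
For a general $y$, the left side is a convex combination of its values at lattice shifts within distance $\sqrt d/L$ of $y$. By the Kolmogorov--Riesz criterion, $(z^L_t)_L$ is relatively compact in $L^1$ for each $t$.

Let $\varphi^L=\Phi(a_Lz^L)$. Summation by parts shows that, for smooth $f$,
\[
\int z^L_tf=\int z^L_0f+\int_0^t\!\!\int\varphi^L_s\,\Delta f\,ds+o(1).
\]
Any subsequence has a further subsequence along which $\varphi^L\to\varphi$ weakly-$*$. Along it, $z^L_t$ converges weakly for every $t$, and hence in $L^1$ and $L^2$, to some $\rho_t$. The pair $(\rho,\varphi)$ satisfies the weak formulation. If $a_L\equiv1$, then $\varphi=\Phi(\rho)$ by continuity of $\Phi$. If $a_L\to\infty$, then $\varphi^L\to1$ locally in measure on $\{\rho>0\}$, so $\varphi\in\mathcal H(\rho)$. By uniqueness, the whole sequence converges.
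\end{proof}

\subsection{Proof of Theorem \ref{hydro}}

By conditioning, it suffices to consider deterministic initial configurations with $\rho^L_0\to\rho_0$ in $H^{-1}$. Let $N$ be the number of particles. Then
\begin{equation}\label{mass}
N=O(a_LL^d),\qquad N-\|z_0\|=o(a_LL^d).
\end{equation}

\smallskip\noindent\emph{Step 1: the discrete norm.}
Let $\Gamma$ be the inverse of $-A$ on functions with zero sum, extended by zero on constants. Put $|f|_{-1}^2=\sum_if(i)\,\Gamma f(i)$ and $\tilde f(y)=f(\lfloor Ly\rfloor)$. Then $L^{-d-2}|f|^2_{-1}$ is comparable to $\|\tilde f-\int\tilde f\|^2_{H^{-1}}$, with constants depending only on $d$.

Indeed, at a frequency $k\in(-L/2,L/2]^d$, the eigenvalue of $-A$ is comparable to $|k|^2/L^2$. The squared discrete Fourier coefficient of $f$ at $k$ is shared among the squared coefficients of $\tilde f$ at the frequencies $k'\equiv k$ mod $L$, in the proportions $\prod_l\operatorname{sinc}^2(\pi k'_l/L)$. These proportions add up to one. The proportion of $k'=k$ is at least $(2/\pi)^{2d}$, and it equals one if $k=0$. Finally, $|k'|\ge|k|$.

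Let $\tau=a_LL^2t$. It follows that $|\eta_0-z_0|^2_{-1}=o(a_L^2L^{d+2})$. By \eqref{mass} and Lemma \ref{scheme}, it remains to prove that
\begin{equation}\label{goal}
\E|\eta_\tau-z_\tau|^2_{-1}=o(a_L^2L^{d+2}).
\end{equation}

\smallskip\noindent\emph{Step 2: evolution of the norm.}
By translation invariance, for every $i$,
\[
\sum_jr(i,j)\,|e_j-e_i|^2_{-1}=-2(A\Gamma e_i)(i)=2(1-L^{-d})\le2 .
\]
Moreover, $-A\Gamma f$ equals $f$ minus its mean, and both $\eta_s$ and $z_s$ conserve mass. Applying the generator, we obtain
\begin{equation}\label{energy}
\frac d{ds}\,\E|\eta_s-z_s|^2_{-1}\le-2\sum_i\E\,\Psi\big(\eta_s(i),z_s(i)\big)+2G\,\big|N-\|z_0\|\big| .
\end{equation}
By \eqref{mass}, the integral of the last term over $[0,\tau]$ is $o(a_L^2L^{d+2})$. Since $\Psi(0,z)\ge0$, we may assume $N\ge1$.

\smallskip\noindent\emph{Step 3: entropy production.}
As $|\Omega_N|\le2^{N+L^d}$ and $|\log W(\eta)|\le N\log G$, we have $U_0-U_\tau\le C(N+L^d)$. The rates are symmetric, so each unordered edge $\{i,j\}$ contributes
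\[
\sum_\xi(Q_{s,i}-Q_{s,j})\log\frac{Q_{s,i}}{Q_{s,j}}
\ge2\sum_\xi\frac{(Q_{s,i}-Q_{s,j})^2}{Q_{s,i}+Q_{s,j}}
\ge\frac1G\,\|Q_{s,i}-Q_{s,j}\|^2
\]
to the integrand in Lemma \ref{prod}. Consequently,
\begin{equation}\label{dirichlet}
\int_0^\tau\sum_{\{i,j\}}\|Q_{s,i}-Q_{s,j}\|^2\,ds=O(a_LL^d).
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Fix $\eps>0$, take $\ell$ from Lemma \ref{oneblock}, and let $L>\ell$. Call $(i,s)$ \emph{good} if $\|Q_{s,j}-Q_{s,i}\|\le1/\ell$ for the $\ell$ sites $j$ that follow $i$ in the first coordinate direction. If $(i,s)$ is not good, then along one of the $\ell$ edges involved the difference has norm greater than $\ell^{-2}$. By \eqref{dirichlet}, the pairs in $\T^d_L\times[0,\tau]$ that are not good have total measure $O(\ell^5a_LL^d)$.

For these pairs, \eqref{coercive} gives
\[
\E\,\Psi(\eta_s(i),z_s(i))\ge-\eps\,\E\eta_s(i)-C_\eps-Ga_L\|\rho_0\|_\infty .
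\]
For good pairs we use Lemma \ref{oneblock}. Altogether,
\[
-\int_0^\tau\sum_i\E\,\Psi(\eta_s(i),z_s(i))\,ds\le\eps\,\tau\big(L^d+\|z_0\|+N\big)+O_\eps(a_L^2L^d).
\]
The first term on the right is $\eps\,O(a_L^2L^{d+2})$, with a constant that does not depend on $\eps$. We integrate \eqref{energy}, divide by $a_L^2L^{d+2}$, and let $L\to\infty$ and then $\eps\to0$. This proves \eqref{goal}. \qed

\end{document}
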